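\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\begin{center}
{\LARGE\bf Invariant varieties of Jouanolou derivations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\delta$ be the Jouanolou derivation in $n\geqslant3$ variables, given by $\delta(x_j)=x_{j+1}^s$ for $j\in\Z_n$, in characteristic zero. We prove that, for $s\geqslant3$, it has no proper invariant subvariety of positive dimension in $\PP^{n-1}$ if and only if $n$ is prime. Previously, only invariant curves and hypersurfaces had been excluded. For these $n$ and $s$ we then determine all algebraic relations between solutions of the systems $x_j'=x_{j+1}^s+f_j(x)$, where the $f_j$ are arbitrary polynomials of degree less than $s$ over an arbitrary differential field. Outside an exceptional curve every such system is strongly minimal, and transcendental solutions are algebraically independent unless two of them differ by an affine substitution of a prescribed form.
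\end{abstract}

\section*{Introduction}

In this paper $k$ is an algebraically closed field of characteristic zero, and $k[X]=k[x_0,\dots,x_{n-1}]$ is a polynomial ring in $n\geqslant3$ variables indexed by $\Z_n=\Z/n\Z$. For an integer $s\geqslant2$, the {\it Jouanolou derivation} $\delta$ of $k[X]$ is defined by
$$
\delta(x_j)=x_{j+1}^s,\quad\mbox{for}\quad j\in\Z_n .
$$
An ideal is {\it stable} if the derivation maps it into itself, and a closed subset of $\PP^{n-1}$ is {\it invariant} if its ideal is stable. Invariant hypersurfaces correspond to Darboux polynomials, and so they govern the rational constants of $\delta$. Invariant varieties of higher codimension describe the algebraic relations satisfied by individual solutions of the system $x_j'=x_{j+1}^s$.

Jouanolou \cite{Jou} proved that for $n=3$ there is no invariant curve. Two generalizations of this theorem are known. The first concerns hypersurfaces. Maciejewski, Moulin Ollagnier, Nowicki and Strelcyn \cite{Mac} proved that $\delta$ has no nontrivial rational constants when $n$ is prime, and \.Zo\l\c{a}dek \cite{Zol} excluded invariant hypersurfaces for every $n\geqslant3$. The second concerns curves: Lins Neto and Soares \cite{LNS} proved that there are no invariant curves when $n$ is odd. As far as we know, the dimensions $2,\dots,n-3$ have remained open for every $n\geqslant5$.

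More is known for very general equations. Soares \cite{Soa} constructed a foliation of $\PP^3$ without invariant curves and surfaces. Coutinho and Pereira \cite{CP} proved that a very general foliation by curves of degree at least two has no proper invariant subvariety of positive dimension. Using this, Jaoui \cite{Jao} proved that very general polynomial vector fields are strongly minimal; see also DeVilbiss and Freitag \cite{DF}. The last three results do not decide the question for any given equation with rational coefficients.

We prove that, for $s\geqslant3$, the derivation $\delta$ has no invariant subvariety of dimension $1,\dots,n-2$ if and only if $n$ is prime (Theorem~\ref{Main}). So, for $n$ prime, every nonsingular leaf of the Jouanolou foliation is Zariski dense, and we can list all stable prime ideals of $k[X]$ (Corollary~\ref{Ideals}).

The theorem gives complete information on a large class of differential equations. Let $n$ be an odd prime, let $s\geqslant3$, and consider a system
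$$
x_j'=x_{j+1}^s+f_j(x_0,\dots,x_{n-1}),\qquad \deg f_j<s,
$$
over any differential field. No genericity is required of the $f_j$. We show that such a system is strongly minimal outside a curve of bounded degree (Theorem~\ref{SM}). We also show that transcendental solutions of such systems, taken outside these curves, are algebraically independent, unless two of them are related by a cyclic shift, a multiplication of the coordinates by roots of unity, and a translation (Theorem~\ref{Indep}). This gives explicit strongly minimal and geometrically trivial equations over $\Q$ of every odd prime order.

For $s=2$ our result is partial. It covers $n=3,5,7,13,17$ and some further primes (Theorem~\ref{Main}), but not all primes.

In the proof, a minimal counterexample determines a subgroup of $\Z_n^*$, and the Chern numbers of the counterexample become sums of cyclotomic numbers. For $s\geqslant4$ these sums violate the Hodge index theorem or the positivity of Chern classes. For odd $s$ we use the cyclotomic derivation $d(x_j)=x_{j+1}$, studied by Moulin Ollagnier and Nowicki \cite{MN}. After a monomial change of variables, $\delta$ becomes a $2$-adic perturbation of $d$, and an invariant line of $d$ survives this perturbation.

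Several of the tools are borrowed. Residue formulas were applied to invariant varieties in \cite{LNS} and \cite{Soa2}, nonresonant singular points in \cite{CP}, and Galois conjugation of singular points in \cite{CR}. The arguments with leading forms and with ramification in the last two sections follow ideas of Nishioka \cite{Nis1}, \cite{Nis2} on the first Painlev\'e equation.

\section{Notations and basic facts}\label{SecN}

Unless stated otherwise, $n$ is an odd prime and $s\geqslant2$. We fix a primitive $n$-th root of unity $\E$, and we put
$$
N=\frac{s^n-1}{s-1},\qquad e_j=(1,\E^j,\E^{2j},\dots,\E^{(n-1)j}),\qquad \lambda_j=s\E^j-1 .
$$
The vectors $e_j$, $j\in\Z_n$, form a basis of $k^n$. The numbers $\E,\dots,\E^{n-1}$ form a $\Z$-basis of $\Z[\E]$.

We use the following results of Seidenberg \cite{Sei1}, \cite{Sei2} on derivations of noetherian $\Q$-algebras. The minimal primes of a stable ideal are stable. The singular locus of an invariant variety is invariant. A derivation of a domain preserves its integral closure.

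The invariant points of $\PP^{n-1}$ are called {\it singular points of $\delta$}. They are the points $[x]$ such that $x_{j+1}^s=cx_j$ for all $j$ and some $c\in k$. Here $c\neq0$, so after rescaling $x$ we may take $c=1$. Let $\Gamma$ be the group of diagonal matrices $(\gamma_j)$ with $\gamma_j=\gamma_{j+1}^s\ne0$. It is cyclic of order $s^n-1$ and commutes with $\delta$. Its image $G$ in $\mathrm{PGL}_n$ has order $N$ and permutes the singular points simply transitively. One of these points is $p=[e_0]$.

Near $p$ the foliation is defined by the vector field $v=x_0^{1-s}\delta$. Its linear part on $T_p\PP^{n-1}=k^n/ke_0$ is $(\xi_i)\mapsto(s\xi_{i+1}-\xi_i)$. It has eigenvectors $e_j$ and eigenvalues $\lambda_j$, for $j\in\Z_n^*$.

\begin{lemma}\label{Local}
There are formal coordinates $u_j$, $j\in\Z_n^*$, at $p$ such that $v(u_j)=\lambda_ju_j$ and the $u_j$-axis is tangent to $e_j$. The formal germ at $p$ of an invariant variety is a union of coordinate subspaces.
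\end{lemma}

\begin{proof}
We have $\lambda_j=s\E^j+\sum_{i\neq0}\E^i$. The sum of $s$ times the identity matrix and the all-ones matrix is invertible, so $\lambda_1,\dots,\lambda_{n-1}$ are linearly independent over $\Q$. Poincar\'e's theorem on formal linearization now gives the coordinates. Distinct monomials in the $u_j$ are eigenvectors of $v$ with distinct eigenvalues. So a stable ideal is spanned by monomials modulo each power of the maximal ideal, and therefore it is a monomial ideal. It remains to recall that the formal germ of a variety is reduced.
\end{proof}

The irreducible components of this germ are called {\it branches}. The branch spanned by the axes with indices in $I\subseteq\Z_n^*$ is said to have {\it type} $I$. We define types at the other singular points by moving these points to $p$ with $G$.

We also need the residue formula of Bott, in its version for meromorphic vector fields.

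\begin{theorem}[\cite{Bott}, \cite{BB}, \cite{CL}]\label{Res}
Let $Z$ be a smooth complex projective variety of dimension $m$, let $\mathcal L$ be a line bundle, and let $v$ be a section of $T_Z\otimes\mathcal L$ with only simple zeros. Consider finitely many vector bundles $\mathcal E$, each with a $\C$-linear map of sheaves $\nabla:\mathcal E\to\mathcal E\otimes\mathcal L$ such that $\nabla(f\sigma)=v(f)\sigma+f\nabla\sigma$. Let $\phi$ be a homogeneous polynomial of degree $m$ in their Chern roots, symmetric in the roots of each bundle. Then
$$
\int_Z\phi=\sum_{v(z)=0}\frac{\phi(\nabla_z)}{\det(-v_z)} .
$$
Here $\mathcal L$ is trivialized at $z$, $v_z$ is the linear part of $v$, and $\phi(\nabla_z)$ is obtained by replacing the Chern roots with the eigenvalues of $\nabla$ on the fibres at $z$.
\end{theorem}

\section{Minimal invariant varieties}\label{SecM}

An invariant variety is defined over a countable algebraically closed subfield of $k$, which embeds in $\C$. So we may take $k=\C$ in Sections \ref{SecM}--\ref{SecC}. An irreducible invariant variety of positive dimension is {\it minimal} if it contains no smaller one.

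Let $V$ be minimal, of dimension $m$. Its singular locus is invariant, so it consists of singular points of $\delta$. By Lemma~\ref{Local} the branches of $V$ at these points are smooth. Hence the normalization $Z$ of $V$ is smooth, and $Z\to\PP^{n-1}$ is an immersion. The derivation $\delta$ induces a section of $T_Z\otimes\mathcal O(s-1)$. Its zeros $z$ are simple, and they correspond to the branches of $V$ at the singular points of $\delta$. We write $I(z)$ for the type of such a branch.

The {\it affine tangent space} of $Z$ at a point is the corresponding tangent space of the cone over $Z$. It is a subspace of $\C^n$ of dimension $m+1$. Let $\mathcal E$ be the bundle dual to the bundle of affine tangent spaces, and let $H$ be the hyperplane class. For $I\subseteq\Z_n^*$ we write $\E^I$ for the list $(\E^j)_{j\in I}$, and we put
$$
\pi_I=\prod_{j\in I}(1-s\E^j),\qquad \eta_I=\sum_{j\in I}\E^j .
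$$

\begin{proposition}\label{Chern}
If $\phi$ is a symmetric homogeneous polynomial of degree $i\leqslant m$ in $m+1$ variables, then
\begin{equation}\label{eqChern}
\int_Z\phi(\mathcal E)\,H^{m-i}=s^i\sum_z\frac{\phi(1,\E^{I(z)})}{\pi_{I(z)}} .
\end{equation}
In particular, $V$ contains a singular point of $\delta$.
\end{proposition}

\begin{proof}
We apply Theorem~\ref{Res} with $\mathcal L=\mathcal O(s-1)$. The derivation $\delta$ acts on $\mathcal O(1)$. The bundle $\mathcal E$ is generated by the differentials $\mathrm dx_j$, and $\delta$ acts on it by the Lie derivative $\mathrm dx_j\mapsto sx_{j+1}^{s-1}\mathrm dx_{j+1}$.

By the symmetry $G$ it suffices to consider a zero over $p$, of type $I$. We trivialize $\mathcal L$ by evaluation at $e_0$. The eigenvalue on $\mathcal O(1)$ is $1$. The affine tangent space is spanned by the $e_j$ with $j\in I\cup\{0\}$, so the eigenvalues on $\mathcal E$ are the numbers $s\E^j$ for these $j$. Finally, $\det(-v_z)=\pi_I$. This proves (\ref{eqChern}). For $\phi=1$ the left side is $\deg V>0$, so the sum is not empty.
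\end{proof}

\begin{proposition}\label{Cosets}
There is a subgroup $B$ of $\Z_n^*$ such that the types of the branches at $p$ of all minimal varieties are exactly the cosets of $B$, each occurring once.
\end{proposition}

\begin{proof}
By Proposition~\ref{Chern} and the action of $G$, there is at least one such branch. Suppose that two different branches have an axis in common. If they belong to different minimal varieties, then these varieties meet in an invariant set of positive dimension. If they belong to the same variety, then its singular locus has positive dimension. Both cases contradict minimality. So the types are pairwise disjoint.

For each $a\in\Z_n^*$ some automorphism of $\C$ sends $\E$ to $\E^a$. It fixes $p$, permutes the minimal varieties, and changes a type $I$ into $aI$. Thus the types form a nonempty family of disjoint nonempty subsets of the group $\Z_n^*$, and this family is stable under translations. Such a family consists of the cosets of a subgroup.
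\end{proof}

So there are finitely many minimal varieties, and all of them have dimension $m=|B|$. Let $W$ be their union. It is stable under $G$ and under all automorphisms of $\C$, so it is defined over $\Q$. It is smooth outside the singular points of $\delta$.

{\it From now until Theorem~\ref{Main} we suppose that $\PP^{n-1}$ is not minimal.} This means that the index $r=(n-1)/m$ of $B$ is at least $2$. The letter $C$ will run through the $r$ cosets of $B$. Let $h_i$ be the complete symmetric polynomial of degree $i$.

\begin{corollary}\label{Pos}
For $0\leqslant i\leqslant m$ the number $\sum_C h_i(1,\E^C)/\pi_C$ is real and nonnegative. For $i=0$ it is positive.
\end{corollary}

\begin{proof}
The class $h_i(\mathcal E)$ is the $i$-th Chern class of the globally generated bundle $\mathcal O^n/\mathcal E^*$. Hence $\int_Zh_i(\mathcal E)H^{m-i}\geqslant0$ (see \cite{Ful}, Example 12.1.7), and the inequality is strict for $i=0$. Add the formulas (\ref{eqChern}) for all minimal varieties. Every coset appears $N$ times.
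\end{proof}

\section{Consequences of positivity}\label{SecP}

We first exclude curves. This case is known from \cite{LNS}.

\begin{proposition}\label{Curves}
$m\neq1$.
\end{proposition}

\begin{proof}
If $|\zeta|=1$ and $\zeta\neq-1$, then
$$
\mathrm{Re}\,\frac{1+\zeta}{1-s\zeta}=\frac{(1-s)(1+\mathrm{Re}\,\zeta)}{|1-s\zeta|^2}<0 .
$$
For $m=1$ this contradicts Corollary~\ref{Pos} with $i=1$.
\end{proof}

\begin{proposition}\label{Odd}
$m$ is odd.
\end{proposition}

\begin{proof}
Suppose that $m$ is even. The group $\Z_n^*$ is cyclic, so $-1\in B$. Hence every $\pi_C$ is positive and every $\eta_C$ is real. Let $Z$ be the normalization of one minimal variety, and let $A=c_1(\mathcal E)$. The Hodge index theorem gives
$$
(A^2H^{m-2})\,(H^m)\leqslant(AH^{m-1})^2 .
$$
Put $\mu_z=1/\pi_{I(z)}>0$ and $a_z=s(1+\eta_{I(z)})$. By (\ref{eqChern}) the inequality reads
$$
\Big(\sum\mu_za_z^2\Big)\Big(\sum\mu_z\Big)\leqslant\Big(\sum\mu_za_z\Big)^2 .
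$$
This is the reverse of the Cauchy--Schwarz inequality. So all the $a_z$ are equal, and their common value is the rational number $(AH^{m-1})/(H^m)$. But $\eta_C$ is irrational, because $C$ is a nonempty proper subset of $\Z_n^*$.
\end{proof}

Thus $m\geqslant3$ is odd. The sum of the elements of a coset $C$ is unchanged by multiplication by any $b\in B$, so it is zero in $\Z_n$. Therefore
\begin{equation}\label{eqPhi}
\frac1{\pi_C}=-s^{-m}\,\overline{\Phi_C},\qquad\mbox{where}\quad \Phi_C=\prod_{j\in C}\Big(1-\frac{\E^j}{s}\Big)^{-1}.
\end{equation}
The minus sign leads to a contradiction, because $\Phi_C$ is close to a positive combination of the numbers $h_i(1,\E^C)$ with $i\leqslant m$.

\begin{proposition}\label{Large}
$s\leqslant3$.
\end{proposition}

\begin{proof}
Suppose that $s\geqslant4$, and put $\Psi_C=\sum_{i=0}^ms^{-i}h_i(1,\E^C)$. By Corollary~\ref{Pos} and (\ref{eqPhi}),
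\begin{equation}\label{eqNeg}
\sum_C\Psi_C\overline{\Phi_C}\leqslant0 .
\end{equation}
The full series $\sum_{i\geqslant0}s^{-i}h_i(1,\E^C)$ equals $\frac s{s-1}\Phi_C$. Its $i$-th term has absolute value at most $t_i=\binom{i+m}{m}4^{-i}$. Since $\binom{2m+1}{m}\leqslant4^m$, we have $t_{m+1}\leqslant\frac14$. Moreover $t_{i+1}\leqslant t_i/2$ for $i>m$. Hence $|\Psi_C-\frac s{s-1}\Phi_C|\leqslant\frac12$, and
$$
\mathrm{Re}\,\big(\Psi_C\overline{\Phi_C}\big)\geqslant|\Phi_C|^2-\tfrac12|\Phi_C|\geqslant\tfrac12\big(|\Phi_C|-\tfrac12\big).
$$
On the other hand,
$$
\prod_C\Phi_C=\frac{1-s^{-1}}{1-s^{-n}}>\frac34 .
$$
So the geometric mean of the numbers $|\Phi_C|$ exceeds $\frac34$, and so does their arithmetic mean. Summing over $C$, we contradict (\ref{eqNeg}).
\end{proof}

\begin{proposition}\label{Two}
If $s=2$, then $2^m>n+1$.
\end{proposition}

\begin{proof}
By Corollary~\ref{Pos} with $i=0$ and by (\ref{eqPhi}), we have $\sum_C\Phi_C<0$. Expanding in geometric series, we get
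$$
m\sum_C\Phi_C=\sum_{a\in\Z_n^*}\prod_{b\in B}\Big(1-\frac{\E^{ab}}2\Big)^{-1}=n\sum_\alpha2^{-|\alpha|}-2^m .
$$
Here $\alpha$ runs through the families $(\alpha_b)_{b\in B}$ of nonnegative integers with $\sum\alpha_bb=0$ in $\Z_n$, and $|\alpha|=\sum\alpha_b$. The constant families alone contribute $2^m/(2^m-1)$ to the last sum. Hence $n<2^m-1$.
\end{proof}

\section{Reduction to the cyclotomic derivation}\label{SecC}

It remains to treat $s=3$. The argument of this section works for every odd $s$, and we assume only that $s$ is odd.

Let $T\subset\PP^{n-1}$ be the torus on which no coordinate vanishes. Put
$$
y_j=x_{j+1}^s/x_j,\qquad q_j=x_{j+1}/x_j .
$$
The maps $\alpha=[y]$ and $\beta=[q]$ are isogenies of $T$; the second one is the geometric form of the mapping $@$ of \cite{MN}. The kernel of $\alpha$ is $G\cdot p$, and the kernel of $\beta$ consists of the points $[e_a]$, $a\in\Z_n$. The differentials of $\alpha$ and $\beta$ at $p$ are diagonal in the basis $(e_j)$.

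Let $d$ be the cyclotomic derivation, $d(x_j)=x_{j+1}$. Put $\bar q=\frac1n\sum q_i$, and define a derivation $D$ of the ring of Laurent polynomials by
$$
D(x_j)=x_{j+1}+(s-1)\,x_j\sum_{i=1}^j(q_i-\bar q),\qquad j=0,\dots,n-1 .
$$
Then
$$
\delta(y_j)=y_j(sy_{j+1}-y_j),\qquad D(q_j)=q_j(sq_{j+1}-q_j)-(s-1)\,\bar q\,q_j .
$$
So the vector fields $\delta/y_0$ and $D/q_0$ on $T$ are the lifts, under $\alpha$ and $\beta$, of one and the same vector field. Put $W'=\beta^{-1}(\alpha(W\cap T))$. The maps $\alpha$ and $\beta$ are \'etale, and $W$ is stable under $G$. Hence Lemma~\ref{Local} and Proposition~\ref{Cosets} give the following facts.

\begin{itemize}
\item[(i)] $W'$ is invariant under $D$, defined over $\Q$, and smooth outside the points $[e_a]$. At these points the vector fields $D$ and $d$ vanish.
\item[(ii)] There are exactly $n-1$ smooth invariant formal curves through $[e_a]$. They are tangent to the vectors $e_{a+j}$, $j\in\Z_n^*$. The one tangent to $e_{a+j}$ lies on exactly one branch of $W'$. The affine tangent space of this branch is spanned by $e_a$ and the vectors $e_{a+jb}$, $b\in B$.
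\end{itemize}

These facts hold over every algebraically closed field of characteristic zero, and for every choice of $\E$. We use them over $\overline{\Q}_2$. Let $\Lambda$ be the ring of integers of the unramified extension $\Q_2(\E)$, and let $\mathbb F=\Lambda/2\Lambda$. The $n$-th roots of unity remain distinct in $\mathbb F$. Since $s$ and $n$ are odd, we have $D=d+2D_1$, where $D_1$ has coefficients in $\Lambda$.

Let $A$ be the $2$-adic completion of the ring
$$
\Lambda\Big[t,\ \prod_{i\in\Z_n}(1-t+\E^it)^{-1}\Big],
$$
and let $\mathfrak a=t(1-t)A$. The ring $A/2A$ is a localization of $\mathbb F[t]$. So $A$ is a regular noetherian domain with trivial Picard group, and hence it is factorial. Its elements can be evaluated at $t=0$ and $t=1$, and $\mathfrak a$ is the ideal of elements vanishing at both points. By Krull's theorem, $A$ embeds in $\Lambda[[t]]$.

The line through $[e_0]$ and $[e_1]$ is invariant under $d$. We lift it to an invariant curve of $D$.

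\begin{lemma}\label{Lift}
There are $g_j\in2\mathfrak a$, for $j\neq0,1$, such that $D$ is tangent to the curve
$$
x(t)=(1-t)e_0+te_1+\sum_{j\neq0,1}g_j(t)e_j .
$$
\end{lemma}

\begin{proof}
Write $x=\sum w_je_j$, and use the affine chart $w_0+w_1=1$ with coordinates $t=w_1$ and $w_j$, $j\ne0,1$. In this chart
$$
d(t)=(\E-1)t(1-t),\qquad d(w_j)=\big(\E^j-1-(\E-1)t\big)w_j .
$$
Put $\vartheta=t(1-t)\frac{\mathrm d}{\mathrm dt}+t$ and $c_j=(\E^j-1)/(\E-1)$. The tangency conditions are
\begin{equation}\label{eqFix}
(\E-1)(\vartheta-c_j)g_j=2F_j(g),\qquad F_j(g)=D_1(w_j)-\frac{\mathrm dg_j}{\mathrm dt}\,D_1(t),
\end{equation}
where $D_1(w_j)$ and $D_1(t)$ are evaluated at $x(t)$. If all $g_j$ belong to $2\mathfrak a$, then the coordinates of $x(t)$ are units of $A$. Moreover $F_j(g)\in\mathfrak a$, because $D_1$ vanishes at $[e_0]$ and $[e_1]$. The maps $F_j$ preserve congruences modulo powers of $2$.

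The operator $\vartheta$ preserves $\mathfrak a$. A direct computation gives
$$
\vartheta^2-\vartheta=t^2(1-t)^2\frac{\mathrm d^2}{\mathrm dt^2},
$$
and this operator maps $A$ into $2\mathfrak a$. So, on $\mathfrak a/2\mathfrak a$,
$$
(\vartheta-c_j)(\vartheta+c_j-1)=-c_j(c_j-1).
$$
For $j\neq0,1$ both $c_j$ and $c_j-1$ are units of $\Lambda$. Hence $\vartheta-c_j$ is bijective on $\mathfrak a$. Now (\ref{eqFix}) is the fixed point equation of a contraction of $(2\mathfrak a)^{n-2}$, and so it has a solution.
\end{proof}

Put $\eta=\eta_B$ and $\bar\eta=\eta_{-B}$.

\begin{lemma}\label{Congr}
In $\mathbb F$ we have $\eta=\E\bar\eta$ or $\eta+1=\E(\bar\eta+1)$.
\end{lemma}

\begin{proof}
At $t=0$ the curve $x(t)$ defines a smooth invariant formal curve through $[e_0]$. Its tangent vector has a nonzero $e_1$-component, so by (ii) it is the curve tangent to $e_1$. In particular it lies on $W'$. As $A$ embeds in $\Lambda[[t]]$, the equations of $W'$ vanish at $x(t)$ identically. In the same way, at $t=1$ we obtain the formal curve through $[e_1]$ which is tangent to $e_0$.

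Let $U$ be the affine tangent space of $W'$ at $x(t)$, defined over the field of fractions of $A$. Let $P\in\bigwedge^{m+1}A^n$ be its Pl\"ucker vector, chosen with coprime coordinates. Then $P(0)$ and $P(1)$ are nonzero. By (ii) they are multiples of the wedge products of the $e_j$ with
$$
j\in\Sigma_0=\{0\}\cup B\qquad\mbox{and}\qquad j\in\Sigma_1=\{1\}\cup(1-B),
$$
respectively.

Let $\partial$ be the derivation of $A$ induced by $D$, and let $J$ be the Jacobian matrix of $(D(x_j))_j$ at $x(t)$. Since $W'$ is invariant, $U$ is stable under $\partial-J$. Let $J$ act on the exterior power as a derivation. Then
$$
\partial P-JP=fP ,
$$
and $f\in A$, because the coordinates of $P$ are coprime. Modulo $2$ we have $\partial=(\E-1)t(1-t)\frac{\mathrm d}{\mathrm dt}$, and $J$ multiplies the wedge product of the $e_j$, $j\in\Sigma$, by $\sigma(\Sigma)=\sum_{j\in\Sigma}\E^j$.

The derivation $\partial$ vanishes at $t=0$ and at $t=1$. So $-f(0)$ and $-f(1)$ are the eigenvalues of $J(0)$ and $J(1)$ on the two wedge products above. In $\mathbb F$ this gives
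$$
f(0)=\sigma(\Sigma_0)=1+\eta,\qquad f(1)=\sigma(\Sigma_1)=\E(1+\bar\eta).
$$
Now choose a coordinate $P_\Sigma$ of $P$, in the basis of wedge products, which is nonzero modulo $2$. In $\mathbb F(t)$ we have
$$
(\E-1)\,t(1-t)\,\frac1{P_\Sigma}\frac{\mathrm dP_\Sigma}{\mathrm dt}=f+\sigma(\Sigma).
$$
The values of the left side at $t=0$ and $t=1$ are integer multiples of $\E-1$. Hence $f(0)+f(1)$ equals $0$ or $1+\E$ in $\mathbb F$. This is the assertion.
\end{proof}

\begin{proposition}\label{Even}
The integer $s$ cannot be odd.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{Congr} with $\E^b$ in place of $\E$, for each $b\in B$. This changes neither $\eta$ nor $\bar\eta$. Since $m\geqslant3$, there is $c\in\{0,1\}$ such that the equality $\eta+c=\E^b(\bar\eta+c)$ holds in $\mathbb F$ for two different values of $b$. Then $\bar\eta+c=0$, and so $\eta=\bar\eta$ in $\mathbb F$.

The root $\E\in\overline{\Q}_2$ was arbitrary, and $2$ is unramified in $\Z[\E]$. Therefore $2$ divides $\eta-\bar\eta$ in $\Z[\E]$. But $m$ is odd, so $B$ and $-B$ are disjoint. Hence $\eta-\bar\eta$ has a coordinate equal to $1$ in the basis $\E,\dots,\E^{n-1}$, a contradiction.
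\end{proof}

We call a pair $(n,s)$ {\it admissible} if $n$ is an odd prime and either $s\geqslant3$, or $s=2$ and the largest odd divisor $m_0$ of $n-1$ satisfies $2^{m_0}\leqslant n+1$.

\begin{theorem}\label{Main}
If $(n,s)$ is admissible, then the only irreducible invariant subvarieties of $\PP^{n-1}$ are the $N$ singular points and $\PP^{n-1}$ itself. In particular, for arbitrary integers $n\geqslant3$ and $s\geqslant3$, the Jouanolou derivation has no invariant subvariety of dimension $1,\dots,n-2$ if and only if $n$ is prime.
\end{theorem}

\begin{proof}
Let $n$ be an odd prime, and suppose that $\PP^{n-1}$ is not minimal. By Propositions \ref{Large} and \ref{Even} we have $s=2$. By Propositions \ref{Odd} and \ref{Two}, the number $m$ is an odd divisor of $n-1$ with $2^m>n+1$. So the pair $(n,s)$ is not admissible.

If $n$ has a divisor $l$ with $1<l<n$, then the equations $x_j=x_{j+l}$, $j\in\Z_n$, define an invariant linear subspace of dimension $l-1$.
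\end{proof}

\section{Solutions in differential fields}\label{SecS}

Let $K$ be an algebraically closed differential field of characteristic zero. A {\it Jouanolou system} over $K$ is a system
\begin{equation}\label{eqSys}
x_j'=x_{j+1}^s+f_j(x_0,\dots,x_{n-1}),\qquad j\in\Z_n,
\end{equation}
where $(n,s)$ is admissible and the $f_j\in K[X]$ have degree less than $s$. Solutions are taken in differential extensions of $K$. The system extends the derivation of $K$ to $K[X]$. The stable prime ideals of $K[X]$ are exactly the ideals of relations of solutions.

\begin{lemma}\label{Cone}
For every solution $a$ of (\ref{eqSys}), the number $\trdeg_KK(a)$ is $0$, $1$ or $n$.
\end{lemma}

\begin{proof}
Let $V\subseteq K^n$ be the variety of the ideal of relations of $a$. Let $P$ belong to this ideal, and let $P^+$ be its leading form. Extend $\delta$ to $K[X]$ by $K$-linearity. Then $\delta(P^+)$ is either zero or the leading form of $P'$. So the ideal of leading forms is stable under $\delta$. If $\dim V>0$, this ideal defines a subset of $\PP^{n-1}$ of dimension $\dim V-1$. Now apply Theorem~\ref{Main} over $K$.
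\end{proof}

To describe the case of curves, we study the system near the point $p$ of the hyperplane at infinity. Put $z=1/x_0$, put $y_j=x_j/x_0-1$ for $j\neq0$, and let $\partial$ be the derivation $u\mapsto z^{s-1}u'$. The system becomes
$$
\partial z=R_0(z,y)=-z+\cdots,\qquad \partial y=R(z,y)=My+cz+\cdots .
$$
Here $R_0$ and $R$ are polynomial, the dots denote terms of degree at least two, $c$ is a vector, and the matrix $M$ has eigenvalues $\lambda_j$, $j\neq0$. None of these eigenvalues is rational. Hence there is a unique vector $\varphi=\sum_{i\geqslant1}\varphi_iz^i$ of series over $K$ such that
\begin{equation}\label{eqBranch}
R_0(z,\varphi)\,\frac{\mathrm d\varphi}{\mathrm dz}+z^{s-1}\sum_i\varphi_i'z^i=R(z,\varphi).
\end{equation}
Indeed, this equation expresses $(M+i)\varphi_i$ through the earlier coefficients and their derivatives.

An element of $\Gamma$ transforms a Jouanolou system into a Jouanolou system. So we obtain one formal curve $y=\varphi(z)$ at each of the $N$ singular points at infinity. We call these curves the {\it branches at infinity}. They do not change when $K$ is extended.

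Let $F\supset K$ be a differential field which is complete for a discrete valuation $\ord$, trivial on $K$. Let $\varpi$ be a uniformizer, and put $\theta=\varpi'/\varpi$. We say that the valuation is {\it transversal} if $\ord u'>\ord\theta$ whenever $\ord u\geqslant0$. In this case the derivation is continuous, and every $u\neq0$ satisfies
\begin{equation}\label{eqLog}
u'=\theta u\,(\ord u+o(1)),
\end{equation}
where $o(1)$ denotes an element of positive order.

\begin{lemma}\label{Pole}
Assume that the valuation is transversal. Let $a\in F^n$ be a solution of (\ref{eqSys}), and assume that some $a_j$ has negative order. Then $a$ lies on one of the branches at infinity. In particular, $K(a)\subseteq K((1/a_0))$.
\end{lemma}

\begin{proof}
Let $-\nu=\min_j\ord a_j$. We compare the terms of least order in (\ref{eqSys}), using (\ref{eqLog}). We find that $\ord\theta=-(s-1)\nu$, and that $\ord a_j=-\nu$ if and only if $\ord a_{j+1}=-\nu$. So all the $a_j$ have order $-\nu$, and $a_{j+1}^s/a_j=-\nu\theta(1+o(1))$ for all $j$. Thus $[a]$ specializes to a singular point of $\delta$, and we may assume that this point is $p$.

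Now evaluate $z$ and $y$ at $a$, and put $\rho=y-\varphi(z)$. By (\ref{eqBranch}) we have $\partial\rho=(M+o(1))\rho$. Suppose that $\rho\neq0$, and let $\nu'$ be the least order of its coordinates. We have $\partial z=-z(1+o(1))$ and $\ord z=\nu$. So (\ref{eqLog}) shows that $\partial\rho+(\nu'/\nu)\rho$ has order greater than $\nu'$. Hence $-\nu'/\nu$ is an eigenvalue of $M$, which is impossible.
\end{proof}

Let $E$ be the union of the irreducible algebraic curves in $K^n$ which contain a branch at infinity. We call $E$ the {\it exceptional curve} of the system. It may be empty.

\begin{theorem}\label{SM}
The exceptional curve of a Jouanolou system has degree at most $N$. If $K_1\supseteq K$ is any differential field and $a$ is a solution which does not lie on $E$, then $\trdeg_{K_1}K_1(a)$ is $0$ or $n$. In other words, the set of solutions outside $E$ is strongly minimal.
\end{theorem}

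\begin{proof}
We may assume that $K_1$ is algebraically closed. A formal curve over $K$ which lies on an algebraic curve over $K_1$ lies on one over $K$. So we may take $K_1=K$.

Let $a$ be a solution with $\trdeg_KK(a)=1$. Complete $K(a)$ at a place where some $a_j$ has a pole. The completion is $K((\varpi))$, and
$$
\Big(\sum c_i\varpi^i\Big)'=\sum c_i'\varpi^i+\theta\sum ic_i\varpi^i .
$$
If $\ord\theta\geqslant0$, then differentiation never lowers the order, and this contradicts (\ref{eqSys}). So $\ord\theta<0$, and the valuation is transversal. By Lemma~\ref{Pole}, $a$ lies on $E$. Together with Lemma~\ref{Cone}, this proves the second assertion.

By (\ref{eqBranch}), each component of $E$ has a stable ideal. The argument just given shows that all its places at infinity are among the $N$ branches. These branches are transverse to the hyperplane at infinity. Hence $\deg E\leqslant N$.
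\end{proof}

If all the $f_j$ are zero, then $\varphi=0$, and $E$ is the union of the $N$ lines in $K^n$ which correspond to the singular points. We call them the {\it singular lines}. Taking $K=k$ with the zero derivation, we get the following.

\begin{corollary}\label{Ideals}
If $(n,s)$ is admissible, then the prime ideals of $k[X]$ which are stable under $\delta$ are the zero ideal, the ideals of the $N$ singular lines, and $(x_0,\dots,x_{n-1})$.
\end{corollary}

\section{Algebraic independence of solutions}\label{SecI}

We now consider several solutions at once. They may satisfy the same system or different ones.

\begin{theorem}\label{Indep}
For $i=1,\dots,l$, let $a^{(i)}$ be a solution of a Jouanolou system over $K$ with parameters $(n_i,s_i)$. Assume that all these solutions lie in one differential field, and that each $a^{(i)}$ is transcendental over $K$ and does not lie on the exceptional curve of its system. Then one of the following holds.
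\begin{itemize}
\item[(1)] The $n_1+\dots+n_l$ elements $a^{(i)}_j$ are algebraically independent over $K$.
\item[(2)] There are $h\neq i$ with $(n_h,s_h)=(n_i,s_i)=(n,s)$, and there are $\gamma\in\Gamma$, $c\in\Z_n$ and $b\in K^n$, such that
$$
a^{(i)}_j=\gamma_j\,a^{(h)}_{j+c}+b_j\quad\mbox{for all}\quad j\in\Z_n .
$$
\end{itemize}
\end{theorem}

\begin{proof}
Assume that (1) fails. We may suppose that $s_1\leqslant\dots\leqslant s_l$, and that the coordinates of $a^{(1)},\dots,a^{(l-1)}$ are algebraically independent. They generate a polynomial ring $S$ over $K$, in $\mu=n_1+\dots+n_{l-1}$ variables. Let $F$ be its field of fractions. Write $a,n,s$ for $a^{(l)},n_l,s_l$. By Theorem~\ref{SM}, we have $\trdeg_KK(a)=n$, and $a$ is algebraic over $F$.

\medskip

{\bf Step 1.} {\it No prime ideal of $S$ of height one is stable.}

Let $\mathfrak p$ be a stable prime ideal. Adjoin the images of $a^{(1)},\dots,a^{(l-1)}$ in $S/\mathfrak p$ to $K$ one after another, and apply Lemma~\ref{Cone} each time. The height of $\mathfrak p$ is then a sum of numbers from the sets $\{0,n_i-1,n_i\}$. Since $n_i\geqslant3$, it is not $1$.

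\medskip

{\bf Step 2.} {\it The elements $a_j$ are integral over $S$.}

Let $P\in S$ be irreducible. Extend the $P$-adic valuation to a valuation $\ord$ of $F(a)$, with ramification index $\kappa$, and pass to the completion. Its valuation ring is $S_1[\varpi]$, where $S_1$ is unramified over the completion of $S_{(P)}$, and $\varpi^\kappa=uP$ for a unit $u$ of $S_1$. The derivation preserves $S_1$, and $P'$ is a unit by Step~1. Hence
$$
\theta=\frac1\kappa\Big(\frac{u'}u+\frac{P'}P\Big)
$$
has order $-\kappa$, while the derivative of any element of $S_1[\varpi]$ has order at least $1-\kappa$. So the valuation is transversal.

Suppose that some $a_j$ has negative order. By Lemma~\ref{Pole}, the restriction of the valuation to $K(a)$ has residue field $K$. Then the residue field of $F(a)$ has transcendence degree at most $\trdeg_{K(a)}F(a)=\mu-n$ over $K$. But this transcendence degree equals $\mu-1$, a contradiction. So the $a_j$ have nonnegative order for all these valuations, and they are integral over $S$.

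\medskip

{\bf Step 3.} {\it The elements $a_j$ belong to $S$.}

The derivation preserves $S[a]$. By Seidenberg's theorem it preserves the integral closure $\widetilde S$ of $S$ in $F(a)$. So it preserves the complete valuation rings of Step~2. Since $\ord\varpi'=1-\kappa$, we get $\kappa=1$. By purity of the branch locus, $\widetilde S$ is \'etale over $S$. The affine space over $K$ is simply connected, so $\widetilde S=S$.

\medskip

{\bf Step 4.} {\it Assertion (2) holds.}

Let $\nu\geqslant1$ be the largest degree of the polynomials $a_j$. The left sides of (\ref{eqSys}) have degree at most $\nu+s-1$, and one of the right sides has degree $s\nu$. Hence $\nu=1$.

Let $\ell_j$ be the linear part of $a_j$. Let $\delta_s$ be the $K$-linear derivation of $S$ which sends $a^{(h)}_j$ to $(a^{(h)}_{j+1})^s$ if $s_h=s$, and to $0$ otherwise. The terms of degree $s$ in (\ref{eqSys}) give $\delta_s(\ell_j)=\ell_{j+1}^s$. The left side is a linear combination of powers of variables, so every $\ell_j$ is a multiple of a single variable. If $\ell_{j+1}=\gamma_{j+1}a^{(h)}_{j+c+1}\neq0$, then $s_h=s$ and $\ell_j=\gamma_{j+1}^sa^{(h)}_{j+c}$. Going once around the cycle, we see that $n_h$ divides $n$. So $n_h=n$ and $(\gamma_j)\in\Gamma$.
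\end{proof}

For the systems $x_j'=x_{j+1}^s$ the result takes the following form. We call two solutions of such a system {\it equivalent} if they differ by an element of $\Gamma$ and a cyclic shift of the indices.

\begin{corollary}\label{Mero}
Consider finitely many solutions of systems $x_j'=x_{j+1}^s$ with admissible parameters, all meromorphic in the variable $t$ on a common domain. Assume that none of them lies on a singular line, and that no two are equivalent. Then $t$ and all the coordinates of these solutions are algebraically independent over $\C$.
\end{corollary}

\begin{proof}
Take for $K$ the algebraic closure of $\C(t)$. By Corollary~\ref{Ideals}, each solution has transcendence degree $n\geqslant3$ over $\C$. So it is transcendental over $K$, and Theorem~\ref{Indep} applies. In case (2), substitution in the system and comparison of the terms of degree $s-1$ give $b=0$. Then the two solutions are equivalent, which was excluded.
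\end{proof}

For example, the solution with initial value $(1,0,\dots,0)$ consists of $n$ power series with rational coefficients which are algebraically independent over $\C(t)$.

Two questions remain open. The first is whether Theorem~\ref{Main} holds for $s=2$ and every odd prime $n$. By Section~\ref{SecP}, a minimal counterexample would have odd dimension $m$, with $m\mid n-1$ and $2^m>n+1$. The second concerns composite $n$. Are the $G$-translates of the linear subspaces $\{x_j=x_{j+l}\}$, for $l\mid n$, the only irreducible invariant varieties?

\begin{thebibliography}{99}

\bibitem{BB} P.~Baum, R.~Bott, {\it On the zeroes of meromorphic vector fields}, in: Essays on Topology and Related Topics, Springer, 1970, 29--47.

\bibitem{Bott} R.~Bott, {\it Vector fields and characteristic numbers}, Michigan Math. J. 14 (1967), 231--244.

\bibitem{CL} J.~B.~Carrell, D.~I.~Lieberman, {\it Vector fields and Chern numbers}, Math. Ann. 225 (1977), 263--273.

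\bibitem{CP} S.~C.~Coutinho, J.~V.~Pereira, {\it On the density of algebraic foliations without algebraic invariant sets}, J. Reine Angew. Math. 594 (2006), 117--135.

\bibitem{CR} S.~C.~Coutinho, B.~F.~M.~Ribeiro, {\it On holomorphic foliations without algebraic solutions}, Experiment. Math. 10 (2001), 529--536.

\bibitem{DF} M.~DeVilbiss, J.~Freitag, {\it Generic differential equations are strongly minimal}, arXiv:2106.02627.

\bibitem{Ful} W.~Fulton, {\it Intersection Theory}, second edition, Springer, 1998.

\bibitem{Jao} R.~Jaoui, {\it On the density of strongly minimal algebraic vector fields}, arXiv:2301.06362.

\bibitem{Jou} J.-P.~Jouanolou, {\it \'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem{LNS} A.~Lins Neto, M.~G.~Soares, {\it Algebraic solutions of one-dimensional foliations}, J. Differential Geom. 43 (1996), 652--673.

\bibitem{Mac} A.~Maciejewski, J.~Moulin Ollagnier, A.~Nowicki, J.-M.~Strelcyn, {\it Around Jouanolou non-integrability theorem}, Indag. Math. 11 (2000), 239--254.

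\bibitem{MN} J.~Moulin Ollagnier, A.~Nowicki, {\it Constants of cyclotomic derivations}, arXiv:1301.6251.

\bibitem{Nis1} K.~Nishioka, {\it A note on the transcendency of Painlev\'e's first transcendent}, Nagoya Math. J. 109 (1988), 63--67.

\bibitem{Nis2} K.~Nishioka, {\it Algebraic independence of Painlev\'e first transcendents}, Funkcial. Ekvac. 47 (2004), 351--360.

\bibitem{Sei1} A.~Seidenberg, {\it Derivations and integral closure}, Pacific J. Math. 16 (1966), 167--173.

\bibitem{Sei2} A.~Seidenberg, {\it Differential ideals in rings of finitely generated type}, Amer. J. Math. 89 (1967), 22--42.

\bibitem{Soa} M.~G.~Soares, {\it On algebraic sets invariant by one-dimensional foliations on $\mathbf{C}P(3)$}, Ann. Inst. Fourier 43 (1993), 143--162.

\bibitem{Soa2} M.~G.~Soares, {\it Projective varieties invariant by one-dimensional foliations}, Ann. of Math. 152 (2000), 369--382.

\bibitem{Zol} H.~\.Zo\l\c{a}dek, {\it Multi-dimensional Jouanolou system}, J. Reine Angew. Math. 556 (2003), 47--78.

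\end{thebibliography}

\end{document}
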